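# Many primes divide differences of singular moduli and discriminants of CM curves of genus two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the norm of the difference of any two distinct singular moduli has $\gg\log\log D$ distinct prime factors, where $D$ is the product of their discriminants. This proves Campagna's uniformity conjecture for singular $S$-units, effectively and with both moduli varying. We prove the analogous bound for the number of primes of stable bad reduction of a genus 2 curve whose Jacobian is simple, has complex multiplication, and has maximal real multiplication. For simple Jacobians this proves a conjecture of Habegger and Pazuki, uniformly in the real quadratic field and with any bounded number of bad primes allowed.

## 1. Introduction

Gross and Zagier [GZ] factored the norm of a difference of singular moduli and showed that its prime factors are small. Roskam [Ro] extended their formula to Weber functions, and Lauter and Viray [LV] to more general discriminants. These formulas do not by themselves show that many primes occur. The same question arises in genus 2, where a curve with CM Jacobian can degenerate to two elliptic curves at finitely many primes.

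### Previous results

Habegger [Ha] proved that only finitely many singular moduli are units. Bilu, Habegger and Kühne [BHK] proved that none is, and Li [Li] proved that no difference of singular moduli is a unit. Herrero, Menares and Rivera-Letelier [HMR] proved that, for a *fixed* singular modulus $j_0$ and a *fixed* finite set $S$ of primes, $j-j_0$ is an $S$-unit for only finitely many singular moduli $j$. Their proof is ineffective. Campagna [Ca] obtained effective results for certain special sets $S$. He conjectured that for each $s$, only finitely many singular moduli are $S$-units for some $S$ with $\#S=s$.

Habegger and Pazuki [HP] proved that only finitely many genus 2 curves over $\overline{\mathbb Q}$ have potentially good reduction *everywhere* and CM by the *maximal* order of a *cyclic* quartic field containing a *fixed* real quadratic field $F$. This was made explicit under GRH in [FLL]. Habegger and Pazuki conjectured finiteness for all CM orders containing $\mathcal O_F$. They also asked whether $F$ may vary, and whether a finite set of bad primes may be allowed.

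### New results

Throughout, constants are absolute and effectively computable, $D$ is sufficiently large, and
$$\mathcal L=\frac{\log D}{\log\log D}.$$

**Theorem A.** *Let $j_1\neq j_2$ be singular moduli of arbitrary discriminants $D_1,D_2$, and put $D=D_1D_2$. Then the norm of $j_1-j_2$ has $\gg\log\log D$ distinct prime factors.*

Now let $C/\overline{\mathbb Q}$ be a curve of genus 2 whose Jacobian $A$ is simple and has CM by a quartic field $K$. Let $F\subset K$ be the real quadratic subfield and $\Delta$ its discriminant. Assume that $\mathcal O=\operatorname{End}A$ contains $\mathcal O_F$, and put $D=\operatorname{disc}(\mathcal O)/\Delta$. Then $D\ge\operatorname{disc}(\mathcal O)^{1/2}$.

Choose a number field $k$ over which $C$ has stable reduction. Each geometric fibre is either smooth or consists of two elliptic curves meeting in a node. Let $n_w$ be the thickness of the node at the place $w$, with $n_w=0$ for a smooth fibre. Put
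$$b_p=\frac1{[k:\mathbb Q]}\sum_{w\mid p}n_w\log Nw .$$
Call $p$ *bad* if $b_p>0$. Let $h(A)$ be the stable Faltings height.

**Theorem B.** *The curve $C$ has $\gg\log\log D$ bad primes. Moreover,*
$$\sum_p b_p=5h(A)+O(\mathcal L),\qquad h(A)\gg\log D,\qquad b_p\le\varepsilon_p\log p+O(\mathcal L),$$
*where $\varepsilon_p=1$ if $p$ divides both $\Delta$ and $[\mathcal O_K:\mathcal O]$, and $\varepsilon_p=0$ otherwise.*

Only finitely many pairs or curves have a given $D$. Hence:

**Corollary.** *For each $s$, only finitely many pairs of distinct singular moduli have a difference whose norm has at most $s$ prime factors. Only finitely many curves as in Theorem B, with $F$, $K$ and $\mathcal O$ all varying, have at most $s$ bad primes. In both cases $D\le\exp\exp O(s+1)$.*

Theorem B does not cover non-simple Jacobians or orders that do not contain $\mathcal O_F$.

### Method

As in [Ha, HP], we compare a height of size $\gg\log D$ with its local contributions. As in [BHK], we replace equidistribution by counting. The invariants we count are essentially those of [GZ] and [BY].

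There are two main new estimates. The first bounds the contribution of a place uniformly in the place, the fields and the conductors (§§2–4). The second bounds the contribution of the cusp of the Siegel threefold uniformly in $F$ (§7). The use of a sieve on torus orbits in §7 is inspired by Khayutin [Kh].

### Conventions

Fix embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and into each $\overline{\mathbb Q}_p$, with $v_p(p)=1$. The letter $\pi$ denotes a nonzero nonunit of $\overline{\mathbb Z}_p$. Brackets $\langle\cdot\rangle$ denote the mean over Galois conjugates, and $\tau$ applied to an integer or ideal is the divisor function. We write $X\preceq Y$ for $X\le e^{O(\mathcal L)}Y$. We use three elementary facts.

**(F1)** If $1\le n\le D^{O(1)}$, then $\tau(n)^{O(1)}\preceq1$. The number of integers up to $D^{O(1)}$ composed of primes dividing $n$ is also $\preceq1$, by Rankin's trick with exponent $1/\log\log D$. The same holds for ideals in fields of bounded degree.

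**(F2)** Let $a,r_1,r_2\in\overline{\mathbb Q}_p$ with $a\ne0$. The integers $y$ with $v_p(a(y-r_1)(y-r_2))\ge k$ lie in at most two classes modulo $p^j$, where $j=\max(0,\lceil(k-v_p(a))/2\rceil)$.

**(F3)** For $P\ge2$, uniformly in $p$,
$$\int_1^\infty\min(1,Pq^{-1/6})\frac{dq}q\ll\log P,\qquad \log p\sum_{k\ge1}\min(1,Pp^{-k/6})\ll\log P.$$
For the sum, treat $p\le P^{12}$ and $p>P^{12}$ separately.

## 2. Vectors in a torus orbit of lattices

Let $E$ be a CM field of degree $2d$, with $d\in\{1,2\}$. Let $E_0$ be its real subfield, $\chi$ the character of $E/E_0$, and $d_T=|d_E|/d_{E_0}$. Let $T$ be the torus $t\bar t=1$ over $\mathbb Q$. Its Lie algebra is $E^-=\{\xi:\bar\xi=-\xi\}$.

The *determinant* of a lattice in $E^-$ means its Gram determinant for $\operatorname{Tr}_{E_0/\mathbb Q}(-\xi\xi')$. The lattice $\mathfrak t_0=\{\alpha-\bar\alpha:\alpha\in\mathcal O_E\}$ has determinant $d_T$.

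The map $s\mapsto s/\bar s$ identifies $T$ with $E^\times/E_0^\times$. Give volume one to the image $U_\ell$ of $\mathcal O_{E,\ell}^\times$. By counting points modulo $\ell$, this Haar measure is $L_\ell(1,\chi)\asymp1$ times the one for which $\mathfrak t_0\otimes\mathbb Z_\ell$ has volume one in the Lie algebra. By the class number formula, $[T]=T(\mathbb Q)\backslash T(\mathbb A_f)$ satisfies
$$\operatorname{vol}[T]\asymp h_E/h_{E_0}\asymp\sqrt{d_T}\,L(1,\chi).\tag{2.1}$$

Let $(V,Q)=V_0\perp V_1$ be a rational quadratic space, with bilinear form normalized by $(\lambda,\lambda)=2Q(\lambda)$. Suppose that $V_1$ is an $E$-line on which $Q=\operatorname{Tr}_{E_0/\mathbb Q}\nu$ for a nonzero Hermitian form $\nu$. Let $T$ act by scalars on $V_1$ and trivially on $V_0$, so that $E^-$ kills $V_0$.

The *invariant* of $\lambda=\lambda_0+\lambda_1$ is $a=(\lambda_0,\nu(\lambda_1))$. We abbreviate its second entry to $\nu$. If $\nu\ne0$, then $T(\mathbb Q)$ acts simply transitively on the vectors with this invariant.

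Let $\Gamma\subset V$ be a lattice on which $Q$ is integral. Suppose that $\mathfrak t_1\Gamma\subset\Gamma$ for a lattice $\mathfrak t_1\subset E^-$ of determinant $d_Tf^2\le D^{O(1)}$, where $f$ is a positive integer. We assume nothing about the discriminant of $\Gamma$. Let $\operatorname{mass}(a)$ be the mean, over $t\in[T]$, of the number of vectors in $t\Gamma$ with invariant $a$.

**Lemma 1.** *There is a positive integer $c\le D^{O(1)}$, divisible by $2d_Tf$, with the following property. Suppose that $\operatorname{mass}(a)>0$, that $\nu\ne0$, and that all conjugates of $\nu$ have absolute value at most $2$. Then $c\nu$ is integral. Moreover, there is $g\mid f$ such that, with $G=d_Tg^2$:*

1. *$\operatorname{mass}(a)\preceq L(1,\chi)^{-1}G^{-1/2}$.*
2. *For each prime $\ell$ there are $\mu\in\Gamma_\ell$ with invariant $a$ and a lattice $\mathfrak s\subset E^-_\ell$, of determinant $G$ up to a unit, such that $\mathfrak s\mu\subset\Gamma_\ell$.*
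3. *If $\mathfrak t_0\Gamma_\ell\subset\Gamma_\ell$, then $\ell\nmid g$.*

*Proof.* Take $\lambda\in V$ with invariant $a$, and put $X_\ell=\{t\in T(\mathbb Q_\ell):t\lambda\in\Gamma_\ell\}$. Unfolding gives
$$\operatorname{mass}(a)=\frac{\prod_\ell\operatorname{vol}X_\ell}{\operatorname{vol}[T]}.\tag{2.2}$$
We bound the local volumes in two ways.

*First bound.* We have $\mathfrak t_1\subset\mathcal O_E$, so we can choose $\xi\in\mathfrak t_1$ of size $D^{O(1)}$ that generates $E$. Choose $c$ so that $c$ times the inverse different of $E$ lies in $\xi\mathbb Z[\xi]$. If $\mu$ and $t\mu$ lie in $\Gamma_\ell$ and have invariant $a$, then
$$\operatorname{Tr}_{E/\mathbb Q}(\xi^it\nu)=(\xi^it\mu,\mu)\in\mathbb Z_\ell\qquad(i\ge1).$$
Hence $ct\nu$ is integral at $\ell$. Taking $t=1$ shows that $c\nu$ is integral. It also follows that $X_\ell$ meets at most $4\prod_{\mathfrak l\mid\ell}(1+2\operatorname{ord}_{\mathfrak l}(c\nu))$ cosets of $U_\ell$, where $\mathfrak l$ runs over primes of $E_0$. It meets only one coset if $\ell\nmid cN(c\nu)$. By (F1), the product of $\operatorname{vol}X_\ell$ over any set of primes is $\preceq1$.

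*Second bound.* We use the projection argument behind the Serre–Oesterlé bounds for volumes of $\ell$-adic varieties. For $\mu\in X_\ell\lambda$ put $\mathfrak s_\mu=\{\xi\in E_\ell^-:\xi\mu\in\Gamma_\ell\}$. Then $\mathfrak s_\mu\mu$ is a direct summand of $\Gamma_\ell$. In a fixed basis of $\Gamma_\ell$, some set of $d$ coordinates therefore maps it isomorphically onto $\mathbb Z_\ell^d$.

The corresponding coordinate map $X_\ell\to\mathbb Z_\ell^d$ has Jacobian $1/\operatorname{vol}\mathfrak s_\mu$ at this point. The orbit is cut out by linear equations and $d$ quadrics. By Bézout's theorem, each fibre thus has at most $2^d$ points with nonzero Jacobian. In our applications $\dim V\le5$, so summing over the sets of coordinates gives
$$\operatorname{vol}X_\ell\ll\max_\mu\operatorname{vol}\mathfrak s_\mu .$$

Define $g$ by $|g|_\ell=\min(1,\max_\mu\operatorname{vol}\mathfrak s_\mu)$. Since $\mathfrak s_\mu\supset\mathfrak t_1$, we have $g\mid f$, and assertion 3 follows in the same way. For assertion 2, take a maximizing $\mu$ and shrink $\mathfrak s_\mu$ if necessary. For assertion 1, use (2.1) and (2.2), with the second bound for $\ell\mid g$ and the first for $\ell\nmid g$. ∎

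## 3. Surfaces close to having an extra involution

In this section $A$ is either the Jacobian of Theorem B, or a polarized product $A_1\times A_2$ of elliptic curves with different CM fields $K_1,K_2$. In the second case put $K=K_1\times K_2$, $F=\mathbb Q\times\mathbb Q$ and $\Delta=1$.

In both cases $\mathcal O=\operatorname{End}A$ equals $\mathcal O_F+\mathfrak f\mathcal O_K$ for an ideal $\mathfrak f$ of $\mathcal O_F$, and $H_1(A,\mathbb Z)$ is an invertible $\mathcal O$-module. Let $\mathfrak D=\mathfrak f^2\mathfrak d_{K/F}$ be the relative discriminant of $\mathcal O$. Then $D=\Delta N\mathfrak D$. Let $e\in\mathcal O_F$ have trace zero and satisfy $e^2=\Delta$.

Let $\{\phi_1,\phi_2\}$ be the CM type. Embed $K^-$ in $\mathbb R^2$ by $\xi\mapsto(\xi_1,\xi_2)$, where $\phi_j(\xi)=i\xi_j$. The module
$$\mathfrak t=\{\alpha-\bar\alpha:\alpha\in\mathcal O\}$$
is invertible over $\mathcal O_F$, satisfies $\mathfrak t^2=\mathfrak D$, and has covolume $\sqrt D$.

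Call an endomorphism *special* if it has trace zero and is self-adjoint for the polarization. The special endomorphisms of $H_1(A,\mathbb Q)$ form a quadratic space $V$ of signature $(3,2)$, with $\lambda^2=Q(\lambda)$.

The torus $\tilde T=\{t\in K^\times:t\bar t\in\mathbb G_m\}$ acts on $V$ by conjugation. Its weights are $1$ and the characters $\psi_1(t)\psi_2(t)/t\bar t$, where $\{\psi_1,\psi_2\}$ runs over the four CM types. Galois permutes these types transitively, so the reflex field $E$ is quartic. The weight attached to $\{\phi_1,\phi_2\}$ identifies $\tilde T/\mathbb G_m$ with the torus $T$ of §2, and $V=\mathbb Qe\perp V_1$ as in §2.

The norm-one torus $K^1$ is isogenous to $T$. Hence $K/F$ and $E/E_0$ have the same $L$-function and conductor over $\mathbb Q$. In particular $D=d_T(N\mathfrak f)^2$.

Number the real places of $E_0$ so that $\nu_1\le0$ is the value of $Q$ on the $\mathbb C$-antilinear part of $\lambda$. Then $\nu_2\ge0$.

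An *extra involution* is a special $\lambda\notin\mathbb Qe$ with $\lambda^2=1$. Define:

- $\iota_\infty$ as the supremum of $\log^+(1/|\nu_1|)$ over the extra involutions of $H_1(A,\mathbb Z)$;
- $\iota_p$ as the supremum of the $v_p(\pi)$ for which $A\bmod\pi$ has an extra involution, or $0$ if there is none.

**Proposition 2.** *Put $\mathcal M=\mathcal L+\log^+(1/L(1,\chi))$. Then*
$$\langle\iota_\infty\rangle\ll\mathcal M,\qquad\langle\iota_p\rangle\log p\le\varepsilon_p\log p+O(\mathcal M).$$

*Proof.* **Step 1: Galois orbits.** It suffices to treat each orbit of $\operatorname{Gal}(\overline{\mathbb Q}/E)$. By the main theorem of complex multiplication, this orbit consists of the surfaces $\mathfrak a\otimes_{\mathcal O}A$. Here $\mathfrak a$ is the invertible ideal generated by the reflex norm of a finite idele $s$ of $E$, and the polarization is rescaled by a rational number. The image of this reflex norm in $T$ is $s/\bar s$. By Hilbert 90, the Galois mean is therefore the mean over $t\in[T]$.

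At infinity, let $\Gamma=V\cap\operatorname{End}H_1(A,\mathbb Z)$. The conjugate indexed by $t$ has lattice $t\Gamma$.

**Step 2: the lattice at $p$.** Replace $V$ by the space of special quasi-endomorphisms of the reduction of $A$. This is a positive definite rational representation of $T$. It contains $e$, and it embeds equivariantly in the former $V$ after tensoring with $\mathbb Q_\ell$, for $\ell\neq p$. So either it equals $\mathbb Qe$, and there is nothing to prove, or it again has the form $\mathbb Qe\perp V_1$.

Let $\Gamma$ be the lattice of special endomorphisms of $A\bmod\pi$. The construction $\mathfrak a\otimes_{\mathcal O}A$ commutes with base change and conjugates endomorphism rings by $\mathfrak a$. Thus the conjugate indexed by $t$ again has lattice $t\Gamma$.

Evaluate the standard polynomial $S_4=\sum_\sigma\operatorname{sgn}(\sigma)X_{\sigma(1)}\cdots X_{\sigma(4)}$ on four elements of $\Gamma$. A computation in an orthogonal basis shows that $S_4^2$ is $36$ times their Gram determinant. By the Amitsur–Levitzki identity for $2\times2$ matrices, $S_4$ kills $\operatorname{Lie}(A\bmod\pi)$. Consequently, if $v_p(\pi)>k-1+v_p(36)$, then
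$$q=p^k\ \text{ divides the Gram determinant of any four vectors in }\Gamma_p.\tag{3.1}$$

We now treat both kinds of place together. At infinity take $0<\epsilon\le1$ and $q=1$. At $p$ take $\epsilon=1$ and $q$ as in (3.1). We claim that
$$\operatorname{Prob}_t\big(\exists\lambda\in t\Gamma:\ Q(\lambda)=1,\ 0<|\nu_1|\le\epsilon\big)\preceq\frac{\epsilon^{1/2}q^{-1/4}}{L(1,\chi)},\tag{3.2}$$
unless $q=p$ and $\varepsilon_p=1$. The proposition follows from (3.2) and (F3), since the excluded case contributes at most $\log p$.

**Step 3: the invariants.** An element $\xi\in\mathfrak t$ preserves $\Gamma$, acting by commutators. It acts on $V_1$ through $\xi_E\in E^-$, whose conjugates are $\pm i(\xi_1\pm\xi_2)$. These elements form a lattice of determinant $4D$. So Lemma 1 applies with $f=2N\mathfrak f$.

The two conjugates of $-\xi_E^2$ differ by $4\xi_1\xi_2$. Since $\mathfrak t$ is invertible and $\mathfrak t^2=\mathfrak D$, the numbers $\xi_1\xi_2$ generate $\sqrt{N\mathfrak D}\,\mathbb Z$. Thus some integral combination $\theta$ of the elements $-\xi_E^2$ satisfies $\theta_1-\theta_2=4\sqrt{N\mathfrak D}$.

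For $\lambda$ as in (3.2), put
$$x=(\lambda,e),\qquad\delta=4\Delta-x^2,\qquad n=\operatorname{Tr}(\theta\nu).$$
These are integers; for $n$, use $Q(\xi_E\lambda)=\operatorname{Tr}(-\xi_E^2\nu)$. The trace of $\nu$ is $s=\delta/4\Delta$, so $(x,n)$ determines the invariant $a$. The signs of $\nu_1,\nu_2$ give $|x|\ll\sqrt\Delta$ and $|\nu_2|\le2$.

Let $g$ and $G$ be attached to $a$ by Lemma 1, and put $u=f/g$. Then $G=4D/u^2\ge\Delta$. Set
$$m=4G\,N\nu=-\frac{\Delta}{u^2}(n-\theta_1s)(n-\theta_2s)\ne0.\tag{3.3}$$
Take $\mu$ and a basis $\xi,\xi'$ of $\mathfrak s$ as in Lemma 1(2). The Gram determinant of $\xi\mu,\xi'\mu$ is $m$ up to an $\ell$-adic unit. Hence $m\in\mathbb Z$. Both vectors are orthogonal to $e$ and $\mu$, whose Gram determinant is $\delta$. So (3.1) gives $q\mid\delta m$. In particular $q\le D^{O(1)}$, since $\delta>0$ at a finite place.

Put $q_1=\gcd(q,\delta)$ and $q_2=q/q_1$, so that $q_2\mid m$. Let $\mathfrak c$ be the part of the fractional ideal $(\nu)$ supported above the primes dividing $cq$. Then $\nu\in\mathfrak c$, and (3.3) gives $N\mathfrak c\ge q_2/4G$.

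By (F1) there are $\preceq1$ possible triples $(g,q_1,\mathfrak c)$. Fix one. By Lemma 1(1), it remains to prove that the number of pairs $(x,n)$ belonging to it is
$$\preceq\sqrt{\epsilon G}\,q^{-1/4}.\tag{3.4}$$

**Step 4: counting $x$.** Let $\mathcal X$ be the set of values of $|x|$ that occur. By (F2), and because $q_1\le4\Delta$,
$$\#\mathcal X\ll\sqrt{\Delta/q_1}.\tag{3.5}$$

For a second bound, choose one $\nu_x$ for each $x\in\mathcal X$. The elements $\nu_x$ and $\nu_x-\nu_{x'}$ lie in $\mathfrak c$ and in the box $|\nu_1|\le2\epsilon$, $|\nu_2|\le4$. An axis-parallel rectangle of area less than $N\mathfrak c$ contains at most one point of $\mathfrak c$. So the box contains $O(\epsilon/N\mathfrak c)$ nonzero points of $\mathfrak c$.

For $x\ne x'$, the difference $\nu_x-\nu_{x'}$ has trace $(x'^2-x^2)/4\Delta$. By the divisor bound it determines $(x,x')$ up to $\preceq1$ choices. Therefore $(\#\mathcal X)^2\preceq\epsilon G/q_2$. Since either $\epsilon=1$ or $q=1$, this and (3.5) give
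$$\#\mathcal X\preceq\sqrt{\epsilon G}\,q^{-1/4}.\tag{3.6}$$

**Step 5: counting $n$.** For fixed $x$, the integer $n=\theta_2s+4\sqrt{N\mathfrak D}\,\nu_1$ lies in an interval of length $O(\epsilon u\sqrt{G/\Delta})$. Apply (F2) to (3.3) at the primes dividing $uq$. As $\Delta$ is squarefree apart from a bounded power of $2$, the integer $n$ lies in $\preceq1$ classes to a modulus $\gg u\kappa$. Here $\kappa=1$ at infinity, and
$$\kappa=\max\Big(1,\sqrt{q_2/\gcd(p,\Delta)}\Big)$$
at $p$. By (3.5), the number of pairs is
$$\preceq\#\mathcal X+\frac{\epsilon\sqrt G}{\kappa\sqrt{q_1}}.$$
With (3.6), this proves (3.4) unless $q=q_2=p$ is an odd prime dividing $\Delta$.

In that case we may assume $\varepsilon_p=0$, that is, $p\nmid N\mathfrak f$. Then $p\nmid u$, $v_p(N\mathfrak D)\le1$ and $v_p(s)=-1$. The two factors $n-\theta_is$ differ by $4s\sqrt{N\mathfrak D}$, so one of them has negative valuation. Their product is $p$-integral because $p\mid m$, so the other has positive valuation. Thus $n$ lies in at most two classes modulo $p$. We may take $\kappa=p$, and (3.4) follows. ∎

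## 4. Two elliptic curves with the same CM field

Let $A_1\not\cong A_2$ have CM by orders in the same field $E$. Let $D$ be the product of the discriminants and $f$ the least common multiple of the conductors. Use the lattice
$$\Gamma=\operatorname{Hom}(H_1(A_1,\mathbb Z),H_1(A_2,\mathbb Z)),\qquad Q=\det,$$
at infinity. At a prime $p$ that does not split in $E$, use the lattice of homomorphisms between the two reductions, with $Q=\deg$.

In both cases $V=\Gamma\otimes\mathbb Q$ splits into its $E$-linear part $V_0$ and its $E$-antilinear part $V_1$, each of dimension two. As in §3, the conjugates over $E$ correspond to the lattices $t\Gamma$ with $t\in[T]$. Commutators with the order of conductor $f$ show that $f\mathfrak t_0\Gamma\subset\Gamma$. Thus Lemma 1 applies with $d=1$.

Let $\iota_\infty$ be the supremum of $\log^+(1/|\nu|)$ over the $\lambda\in\Gamma$ with $\det\lambda=1$. Here $\nu\ne0$, because $A_1\not\cong A_2$. For every $p$, let $\iota_p$ be the supremum of the $v_p(\pi)$ with $A_1\cong A_2\bmod\pi$, or $0$ if there is none.

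**Proposition 3.** *We have $\langle\iota_\infty\rangle\ll\mathcal M$ and $\langle\iota_p\rangle\log p\ll\mathcal M$.*

*Proof.* If $p$ splits, an isomorphism modulo $\pi$ gives two distinct Serre–Tate parameters that are congruent modulo $\pi$. Both are roots of unity, so $\iota_p\le1/(p-1)$.

**A congruence at nonsplit primes.** Consider a CM curve whose conductor has $p$-adic valuation $s$. Let $\mathcal R$ be the endomorphism ring of its reduced formal group, $\mathfrak P$ the maximal ideal of $\mathcal R$, and $\mathcal O_s=\mathbb Z_p+p^s\mathcal O_{E,p}$. Keating's formula [Vo, Theorem 2.1] shows that an element of $(\mathcal O_s+\mathfrak P^l)\setminus(\mathcal O_s+\mathfrak P^{l+1})$ lifts modulo $\pi$ only if
$$v_p(\pi)\le\frac2{p-1}+\max\Big(0,\frac{l+1}2-s\Big).$$
Thus, if $v_p(\pi)>r+2/(p-1)$ for an integer $r\ge0$, all endomorphisms modulo $\pi$ lie in $\mathcal O_s+p^{s+r}\mathcal R$.

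Let $\lambda:A_1\to A_2$ be an isomorphism modulo such a $\pi$. Each CM order then embeds in the ring $\mathbb Z_p+p^s\mathcal R$ of the other curve, so the two values of $s$ agree. Choose an isogeny $\varphi:A_2\to A_1$ of degree prime to $p$. Then $\varphi\lambda\in\mathcal O_s+p^{s+r}\mathcal R$.

If $\nu=0$, then $\lambda$ comes from a quasi-isogeny in characteristic zero. It is integral away from $p$, and also at $p$ because $\varphi\lambda\in\mathcal O_s$. It would therefore be an isomorphism. Hence $\nu\ne0$.

Write $\mathcal O_E=\mathbb Z[\omega]$. The commutator $[\omega,\varphi\lambda]$ has norm $d_T\nu\deg\varphi$. It lies in $p^r\mathfrak P$, because $\mathcal R/\mathfrak P$ is commutative. Therefore
$$\nu\ne0,\qquad d_T\nu\in q\mathbb Z_p,\qquad\text{where }q=p^{2r+1}.\tag{4.1}$$

At infinity we impose instead $0<|\nu|\le1/q$, for a real $q\ge1$. By Lemma 1 and (F3), it suffices to show in both cases that, for each $g\mid f$, there are $O(\sqrt G\,q^{-1/6})$ possible $\lambda_0$. Note that $\lambda_0$ determines $\nu=1-Q(\lambda_0)$.

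**The count.** Put $\xi=\sqrt{-G}\in E^-$. By Lemma 1(2), $\lambda_0$ lies in the projection $\Gamma_0\subset V_0$ of the lattice $\{\mu\in\Gamma:\xi\mu\in\Gamma\}$. For $\mu,\mu'$ in the latter lattice, the numbers
$$GQ(\mu_1)=Q(\xi\mu),\qquad G\det\operatorname{Gram}(\mu_1,\mu_1')=(\xi\mu,\mu')^2$$
are integers. Subtracting this Gram matrix from that of $\mu,\mu'$, we find that the values of $Q$ on $\Gamma_0$ and the Gram determinant of $\Gamma_0$ lie in $G^{-1}\mathbb Z$. So $B=GQ|_{\Gamma_0}$ is a positive integral binary form with $|\operatorname{disc}B|\ge G$. Also $G\nu$ is a nonzero integer, and our conditions force $G\ge q$.

Let $\alpha$ be the minimum of $B$. The points with $B\le2G$ number $O(1+G/\alpha)$. They lie on $O(\sqrt\alpha)$ lines parallel to a shortest vector. On each line, $B$ is a quadratic polynomial with leading coefficient $\alpha$, on an interval of length $O(\sqrt{G/\alpha})$. Suppose that each line contains
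$$O\big(1+q^{-1/6}\sqrt{G/\alpha}\big)\tag{4.2}$$
admissible points. Then the total is
$$\ll\min(\sqrt\alpha,1+G/\alpha)+\sqrt G\,q^{-1/6}\ll G^{1/3}+\sqrt G\,q^{-1/6}\ll\sqrt G\,q^{-1/6},$$
as required.

At infinity, $B$ is confined to an interval of length $G/q$, which gives (4.2).

At $p$, we have $\Gamma_p=\{\lambda\in V_p:Q(\lambda)\in\mathbb Z_p\}$. Hence $p\nmid g$, and $\Gamma_{0,p}$ lies between $\Gamma_p\cap V_{0,p}$ and $\frac12(\Gamma_p\cap V_{0,p})$. It follows that $v_p(\alpha)\le2$ for odd $p$, and $v_2(\alpha)=O(1)$. For odd inert $p$ we have $v_p(\alpha)=0$, because $V_0$ contains an isogeny of degree prime to $p$. Now (4.1) and (F2) give (4.2), unless $q=p$ is odd and ramified.

In that last case $Q$ is integral on $\Gamma_{0,p}$. So $B/p$ is integral and has discriminant at least $G/p$ in absolute value. The same count, with no congruence imposed, gives $O(\sqrt{G/p})$ points in total. ∎

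## 5. Proof of Theorem A

Write $j_i=j(\tau_i)=j(A_i)$, and put
$$\rho=\min_{\gamma\in SL_2(\mathbb Z)}\frac{|\tau_1-\gamma\tau_2|^2}{4\operatorname{Im}\tau_1\operatorname{Im}\gamma\tau_2}.$$
Then
$$\log|j_1-j_2|\ge\log\max(1,|j_1|,|j_2|)-O\big(1+\log^+(1/\rho)\big).\tag{5.1}$$
To see this, take both $\tau_i$ in the standard fundamental domain. On compact sets, (5.1) holds because the divisor of $j(\tau_1)-j(\tau_2)$ is the sum of the curves $\tau_1=\gamma\tau_2$. Near the cusp, it holds because $1/j$ is a local coordinate there.

The quotient in the definition of $\rho$ is $|\nu|$ for the corresponding isomorphism $\varphi$ of oriented lattices. If the CM fields differ, such a $\varphi$, or an isomorphism modulo $\pi$, gives the extra involution
$$\begin{pmatrix}0&\varphi^{-1}\\ \varphi&0\end{pmatrix}$$
of $A_1\times A_2$, and at infinity the quotient is its $|\nu_1|$. So in all cases $\log^+(1/\rho)\le\iota_\infty$.

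By [GZ, Proposition 2.3], the normalized valuation of $j_1-j_2$ is half the sum, over $n\geq1$, of the number of isomorphisms modulo the $n$-th power of a uniformizer. Each such number is at most $24$, so $v_p(j_1-j_2)\le12\iota_p$.

Let $H$ be the larger of the Weil heights of $j_1$ and $j_2$. By [BHK, §4],
$$H\gg\log D,\qquad H\gg\sqrt{|D_i|}\,/\operatorname{cl}(D_i),$$
where $\operatorname{cl}$ denotes the class number. The second bound gives $1/L(1,\chi_i)\ll H\log D$ for the character $\chi_i$ of the $i$-th CM field. Our $L(1,\chi)$ is either $L(1,\chi_1)L(1,\chi_2)$ or $L(1,\chi_1)$. Hence
$$\mathcal M\ll\mathcal L+\log H\ll H/\log\log D.$$

Suppose that the norm has $s$ prime factors. The product formula gives
$$\langle\log|j_1-j_2|\rangle=\sum_p\langle v_p(j_1-j_2)\rangle\log p.$$
Apply (5.1) and Proposition 2 or 3, noting that $\varepsilon_p=0$ since $\Delta=1$. We obtain $H\ll(s+1)\mathcal M$. Thus $s+1\gg\log\log D$. ∎

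*Remark.* The theorem also holds for $\beta_1-\beta_2$ whenever $\beta_i^3=j_i$, and hence for the norms of differences of $\gamma_2$-values in [Ro]. Indeed, $\beta_1-\beta_2$ divides $j_1-j_2$, and $|\beta_1-\beta_2|\ge|j_1-j_2|/(3\max_i|j_i|^{2/3})$.

## 6. The Faltings height

From now on $A$ is as in Theorem B, and $\chi$ is the character of $K/F$. The only quadratic subfield of $K$ is $F$.

Let $L^*(s)=d_T^{s/2}\Gamma_{\mathbb R}(s+1)^2L(s,\chi)$. For real $s\ge1$, its logarithmic derivative is
$$Z(s)=\sum_\rho\operatorname{Re}\frac1{s-\rho},$$
where $\rho$ runs over its zeros.

**Lemma 4.** *We have $Z(1)\ge\frac16\log d_T-O(1)$ and*
$$L(1,\chi)\asymp\prod_{N\mathfrak p\le D}\Big(1-\frac{\chi(\mathfrak p)}{N\mathfrak p}\Big)^{-1}\gg(\log D)^{-2}.$$

*Proof.* The first assertion uses positivity, as in Colmez [Co]. A pair of zeros $\rho,1-\bar\rho$ with imaginary part $\gamma$ contributes at least $1/(1+\gamma^2)$ to $Z(1)$, and at most $3/(1+\gamma^2)$ to $Z(2)$. Since $Z(2)=\frac12\log d_T+O(1)$, the assertion follows.

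By Stark [St, Lemmas 3 and 8], $\zeta_K$ has at most one zero within $c_0/\log d_K$ of $1$, for an absolute $c_0>0$. Such a zero is simple, and it is a zero of the zeta function of a quadratic subfield. That subfield must be $F$. So $L(s,\chi)=\zeta_K(s)/\zeta_F(s)$ has no zero in this disc.

Put $s_0=1+1/\log D$. Comparing term by term gives $0\le Z(s)\ll Z(s_0)\ll\log D$ on $[1,s_0]$. Thus $L(1,\chi)\asymp L(s_0,\chi)$. The estimates of Chebyshev and Mertens finish the proof. ∎

**Proposition 5.** $h(A)\ge\frac1{12}\log d_T+\frac14\log N\mathfrak f-O(\log\log D)$.

*Proof.* Let $A\to A'$ be the isogeny of degree $N\mathfrak f$ with $H_1(A',\mathbb Z)=\mathcal O_KH_1(A,\mathbb Z)$. The averaged Colmez formula [AGHM, YZ] says that the mean height, over the CM types, of surfaces with CM by $\mathcal O_K$ is $\frac12Z(1)$ plus an absolute constant. Our four CM types are Galois conjugate. Hence
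$$h(A'^\vee)\ge\tfrac1{12}\log d_T-O(1).$$
Since $A\cong A^\vee$, Faltings' isogeny formula gives
$$h(A)=h(A'^\vee)+\tfrac12\log N\mathfrak f-\sum_{p\mid N\mathfrak f}\langle l_p\rangle\log p,$$
where $l_p$ is the valuation of the determinant of the map $\omega_{A^\vee}\to\omega_{A'^\vee}$ on invariant differentials.

By Fargues [Fa, §II.1] (see also [SW, §4.3]), the Hodge–Tate map $T_pA\otimes\mathcal O_{\mathbb C_p}\to\omega_{A^\vee}$ has cokernel killed by an element of valuation $O(1/p)$. The same holds for $A'$.

Identify the common target, after inverting $p$, with $\mathbb C_p^2$. Do this so that $K$ acts through a CM type $\Psi=\{\psi_1,\psi_2\}$ and an $\mathcal O$-generator of $T_pA$ maps to $(1,1)$. The image for $A$ contains the span of $\Psi(\mathcal O_F)$, whose determinant has valuation $\frac12v_p(\Delta)$. The image for $A'$ is the span of $\Psi(\mathcal O_K)$, whose determinant has valuation
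$$\gamma(\Psi)=\min_{\alpha\in\mathcal O_K}v_p(\psi_1\alpha-\psi_2\alpha)\ge0.$$
Thus $l_p\le\frac12v_p(\Delta)-\gamma(\Psi)+O(1/p)$.

Suppose that $p\mid\Delta$ is odd. Inertia at $p$ in the Galois closure of $K$ is cyclic of order $2$ or $4$, and acts nontrivially on $F$. If its order is $4$, every type has $\gamma\ge1/4$. If its order is $2$, two of the four types have $\gamma\ge1/2$. In both cases $\langle\gamma\rangle\ge1/4$.

So $\langle l_p\rangle\le\frac14+O(1/p)$ for every $p$. Finally, $\sum_{p\mid N\mathfrak f}(\log p)/p\ll\log\log D$. ∎

## 7. The cusp

Choose a period matrix $\Omega=\begin{pmatrix}z_1&z_{12}\\z_{12}&z_2\end{pmatrix}$ of $A$ in Siegel's fundamental domain. Put $Y=\operatorname{Im}\Omega$, with diagonal entries $y_1\le y_2$.

**Proposition 6.** $\langle y_2\rangle\le(\log D)^{o(1)}$, *with an effective $o(1)$.*

Here we cannot afford to lose a factor $e^{O(\mathcal L)}$, so the divisor bound must be supplemented by a sieve.

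*Proof.* **Step 1: short vectors.** Identify $M=H_1(A,\mathbb Z)$ with an $\mathcal O$-ideal, with Riemann form $\operatorname{Tr}_{K/\mathbb Q}(\zeta v\bar w)$ for some $\zeta\in K^-$. Put $\mu(v)=\zeta v\bar v\in K^-\subset\mathbb R^2$.

Let $\Lambda$ be the dual lattice of $\mathfrak t$. It has covolume $D^{-1/2}$. Since $M$ is self-dual, $\mu$ takes local generators of $M$ to local generators of $\Lambda$. So at each prime $\mathfrak p$ of $F$, the map $\mu:M_{\mathfrak p}\to\Lambda_{\mathfrak p}$ is isomorphic to the norm $\mathcal O_{\mathfrak p}\to\mathcal O_{F,\mathfrak p}$. For $0\ne\mu\in\Lambda$ we have
$$1\le N(\mu\Lambda^{-1})=\sqrt{D\Delta}\,|\mu_1\mu_2|\le D\|\mu\|^2.\tag{7.1}$$

The Hermitian norm of $v$ is $2|\mu_1|+2|\mu_2|$. The period $(0,1)$ has Hermitian norm $y_1/\det Y\le4/(3y_2)$. Therefore
$$y_2\le1+\sum_{v\in M,\ 0<\|\mu(v)\|\le1}\|\mu(v)\|^{-1}.\tag{7.2}$$
Haar measure on $[T]$ is invariant under $K^1(\mathbb A_f)$. So it suffices to bound the mean of (7.2) over the lattices $tM$ with $t\in[K^1]$, uniformly in $M$.

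**Step 2: local densities.** Let $\sigma_{\mathfrak p}$ be the density of $\mu(v)$ for a random $v\in M_{\mathfrak p}$, with respect to Haar probability measure on $\Lambda_{\mathfrak p}$. Integrating along the fibres of the norm shows that the local volume in (2.2), for the torus $K^1$, is $L_{\mathfrak p}(1,\chi)\sigma_{\mathfrak p}(\mu)/N\mathfrak f_{\mathfrak p}$. So the mean number of $v$ with $\mu(v)=\mu$ is
$$\ll\frac1{\sqrt D\,L(1,\chi)}\prod_{\mathfrak p}L_{\mathfrak p}(1,\chi)\sigma_{\mathfrak p}(\mu).\tag{7.3}$$

Write $\mu\Lambda^{-1}=\mathfrak b\mathfrak n$, where $\mathfrak b$ is composed of primes dividing $\mathfrak D$ and $\mathfrak n=\mathfrak n(\mu)$ is prime to $\mathfrak D$. The primes not dividing $\mathfrak D$ contribute
$$r(\mathfrak n)=\sum_{\mathfrak d\mid\mathfrak n}\chi(\mathfrak d)$$
to the product in (7.3).

Let $w(\mathfrak b)$ be the probability that a random $v\in\prod_{\mathfrak p\mid\mathfrak D}M_{\mathfrak p}$ gives the ideal $\mathfrak b$. Then $\sum w(\mathfrak b)=1$, and
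$$w(\mathfrak b)\le\tau(\mathfrak b)\beta(\mathfrak b),\qquad\text{where }\ \beta(\mathfrak b)=\frac{N(\mathfrak b+\mathfrak D)^{1/2}}{N\mathfrak b}\le N\mathfrak b^{-1/2}.\tag{7.4}$$
To check this, let $\mathfrak p^k$ exactly divide $\mathfrak b$. The norm is a monic quadratic in one coordinate of $\mathcal O_{\mathfrak p}$, so the local probability is at most $2N\mathfrak p^{-k/2}$. Comparison with the maximal order also bounds it by $(k+1)N\mathfrak f_{\mathfrak p}N\mathfrak p^{-k}$. Use the first bound for $0<k<\operatorname{ord}_{\mathfrak p}\mathfrak D$, and the second for $k\ge\operatorname{ord}_{\mathfrak p}\mathfrak D$.

The function $\sigma_{\mathfrak p}$ is invariant under squares of units. For odd $\mathfrak p$, its restriction to the elements of a fixed valuation is therefore its mean times $1+c_{\mathfrak p}\psi_{\mathfrak p}$. Here $|c_{\mathfrak p}|\le1$, and $\psi_{\mathfrak p}$ is the quadratic character on $\mathfrak b\Lambda/\mathfrak p\mathfrak b\Lambda\cong\mathcal O_F/\mathfrak p$, extended by zero.

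At the $O(1)$ primes dividing $\mathfrak D$ that are even or have norm above $D^{1/100}$, we bound $\sigma_{\mathfrak p}$ by a constant times that mean. Let $P_{\mathfrak b}(\mu)\ge0$ be the product of the factors $1+c_{\mathfrak p}\psi_{\mathfrak p}(\mu)$ over the remaining $\mathfrak p\mid\mathfrak D$.

Fix a smooth $W\ge0$, supported in $1/4\le\|\mu\|\le2$, with $W\ge1$ on $1/2\le\|\mu\|\le1$. Since $\prod_{\mathfrak p\mid\mathfrak D}(1+O(1/N\mathfrak p))\le(\log D)^{o(1)}$, the mean of (7.2) is at most
$$1+\frac{(\log D)^{o(1)}}{L(1,\chi)}\sum_{\mathfrak b,R}w(\mathfrak b)\,R\,S(\mathfrak b,R),\tag{7.5}$$
where
$$S(\mathfrak b,R)=\frac{N\mathfrak b}{R^2\sqrt D}\sum_{\mu\in\mathfrak b\Lambda}W(\mu/R)P_{\mathfrak b}(\mu)\,r(\mathfrak n(\mu)).$$
By (7.1), we need only $N\mathfrak b\le D$ and dyadic $R\in[D^{-1/2},1]$. So there are $\preceq1$ pairs $(\mathfrak b,R)$.

**Step 3: removing the extreme ranges.** For any integral ideal $\mathfrak b$ of $F$, let $m(\mathfrak b)$ be the length of a shortest nonzero vector $\xi$ of $\mathfrak b^{-1}\mathfrak t$, the dual lattice of $\mathfrak b\Lambda$. We claim that
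$$m(\mathfrak b)\gg D^{1/8}\beta(\mathfrak b).\tag{7.6}$$

First, $\xi^2\in\mathfrak b^{-2}\mathfrak D$. Taking norms gives $\|\xi\|\gg(N\mathfrak D)^{1/4}\beta(\mathfrak b)$. Second, $\xi^2\notin\mathbb Q$, because $K$ has no imaginary quadratic subfield. So $1$ and $\xi^2$ are independent vectors of the lattice $\mathfrak b^{-2}(\mathfrak b+\mathfrak D)$, which has covolume $\sqrt\Delta\,\beta(\mathfrak b)^2$. This gives $\|\xi\|\gg\Delta^{1/4}\beta(\mathfrak b)$. The geometric mean of the two bounds is (7.6).

A plane lattice of covolume $v$ and minimal length $l$ has $O(R^2/v+R/l)$ nonzero points of length at most $R$. Its dual has minimal length $l/v$. Thus $S(\mathfrak b,R)\preceq1+1/(R\,m(\mathfrak b))$. By (7.4) and (7.6),
$$w(\mathfrak b)R\,S(\mathfrak b,R)\preceq R\,N\mathfrak b^{-1/2}+D^{-1/8}.$$

Put $X=D^{1/1000}$. By Lemma 4, the terms with $N\mathfrak b>X$ or $R<1/X$ contribute $o(1)$ to (7.5). Since $\sum w(\mathfrak b)R\le2$, it remains to prove that
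$$S(\mathfrak b,R)\le(\log D)^{o(1)}L(1,\chi)\qquad(N\mathfrak b\le X,\ R\ge1/X).\tag{7.7}$$

**Step 4: a level of distribution.** Let $\mathfrak a=\mathfrak b\mathfrak d$, where $\mathfrak d$ is prime to $\mathfrak D$ and $N\mathfrak d\le X$. For a function $\varphi$ on $\mathfrak a\Lambda$, put
$$[\varphi]=\frac{N\mathfrak a}{R^2\sqrt D}\sum_{\mu\in\mathfrak a\Lambda}W(\mu/R)\varphi(\mu).$$
Suppose that $\varphi$ is periodic modulo $\mathfrak m\mathfrak a\Lambda$, where $\mathfrak m\mid\mathfrak D$, and that its normalized Fourier coefficients have absolute value at most $B$. Poisson summation and (7.6), applied to $\mathfrak a\mathfrak m$, give
$$[\varphi]=\hat\varphi(0)\int W+O\Big(B\,N\mathfrak m^{1/2}X^4\big((N\mathfrak m/D)^{1/2}+D^{-1/8}\big)\Big).\tag{7.8}$$

Let $\mathfrak m\ne(1)$ be a product of distinct primes occurring in $P_{\mathfrak b}$, and put $\psi_{\mathfrak m}=\prod_{\mathfrak p\mid\mathfrak m}\psi_{\mathfrak p}$. We claim that
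$$[\psi_{\mathfrak m}]\ll D^{-1/100}.\tag{7.9}$$
If $N\mathfrak m\le D^{0.9}$, this follows from (7.8) and the Gauss sum bound $B=N\mathfrak m^{-1/2}$.

If $N\mathfrak m>D^{0.9}$, then $\Delta<D^{0.1}$. We use the $q$-analogue of van der Corput's method, due to Heath-Brown. Since all primes of $\mathfrak m$ have norm at most $D^{0.01}$, we can factor $\mathfrak m=\mathfrak m_1\mathfrak m_2$ with $D^{0.24}\le N\mathfrak m_1\le D^{0.25}$.

Let $\mu_0$ be a shortest nonzero vector of $\mathfrak m_1\mathfrak a\Lambda$. By Minkowski's theorem and (7.1), we have $\|\mu_0\|\ll XD^{-1/8}$, and the ideal $\mu_0(\mathfrak m_1\mathfrak a\Lambda)^{-1}$ has norm $O(\sqrt\Delta)$.

Put $J=\lfloor D^{1/50}\rfloor$. Translation by $j\mu_0$, for $1\le j\le J$, preserves $\psi_{\mathfrak m_1}$. It changes the smooth weight by $O(J\|\mu_0\|/R)=O(D^{-0.1})$. Averaging over $j$ and applying Cauchy–Schwarz gives
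$$|[\psi_{\mathfrak m}]|^2\ll\frac1J+\max_{j\ne j'}|[\varphi_{j,j'}]|,\qquad\varphi_{j,j'}(\mu)=\psi_{\mathfrak m_2}(\mu+j\mu_0)\psi_{\mathfrak m_2}(\mu+j'\mu_0).$$

At a prime $\mathfrak p\mid\mathfrak m_2$ where the two shifts differ, Weil's bound shows that the local Fourier coefficients are at most $2N\mathfrak p^{-1/2}$. The product of the other primes of $\mathfrak m_2$ has norm $O(J^2\sqrt\Delta)=O(D^{0.09})$. So (7.8) applies to $\varphi_{j,j'}$ with modulus $\mathfrak m_2$ and $B\preceq N\mathfrak m_2^{-1/2}D^{0.045}$. Since $D^{0.65}\le N\mathfrak m_2\le D^{0.76}$, we get $[\varphi_{j,j'}]\ll D^{-0.07}$. This proves (7.9).

Define a positive measure $\mathcal A$ on the ideals prime to $\mathfrak D$ as follows. For each $\mu\in\mathfrak b\Lambda$, give $\mathfrak n(\mu)$ the weight
$$\frac{N\mathfrak b\;W(\mu/R)P_{\mathfrak b}(\mu)}{R^2\sqrt D\,\int W}.$$
Then $\mathcal A$ is supported on $N\mathfrak n\le4D$, and $S(\mathfrak b,R)\ll\int r\,d\mathcal A$. Expanding $P_{\mathfrak b}$ into its $\preceq1$ terms, we obtain from (7.8) and (7.9)
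$$\mathcal A(\mathfrak d\mid\mathfrak n)=\frac1{N\mathfrak d}+O(X^{-5})\qquad(N\mathfrak d\le X).\tag{7.10}$$

**Step 5: the sieve.** We use a version of the method of Erdős and Wolke for sums of multiplicative functions. All ideals in this step are prime to $\mathfrak D$. Put
$$u=\frac{\log\log D}{\sqrt{\log\log\log D}},\qquad z=X^{1/u}.$$
Call an ideal *smooth* if all its prime factors have norm at most $z$. Let $\mathfrak n_z$ be the smooth part of $\mathfrak n$. The remaining part has $O(u)$ prime factors, so
$$r(\mathfrak n)\le(\log D)^{o(1)}r(\mathfrak n_z).$$

Apply Rankin's trick with exponent $\sigma=\log u/\log z$. For $N\mathfrak p\le z$, convexity gives $N\mathfrak p^\sigma\le1+u\log N\mathfrak p/\log z$. Hence
$$\mathcal T:=\sum_{\substack{\mathfrak d\text{ smooth}\\N\mathfrak d>X/z}}\frac1{N\mathfrak d}\ll u^{-u}e^{O(u)}(\log D)^2.$$
This is smaller than any fixed power of $1/\log D$. If $N\mathfrak n_z>X$, then $\mathfrak n$ has a smooth divisor with norm in $(X/z,X]$. So (7.10) gives $\mathcal A(N\mathfrak n_z>X)\ll\mathcal T$.

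Each $\mathfrak n$ in the support of $\mathcal A$ is a product of $O(1)$ ideals, each of which is prime or has norm at most $X$. To see this, repeatedly merge two factors of norm at most $\sqrt X$. It follows that
$$\tau(\mathfrak n)^2\ll\sum_{\mathfrak d\mid\mathfrak n,\ N\mathfrak d\le X}\tau(\mathfrak d)^{O(1)}.$$
By (7.10), we conclude that $\int\tau^2\,d\mathcal A\ll(\log D)^{O(1)}$.

Now expand $r(\mathfrak n_z)=\sum_{\mathfrak d\mid\mathfrak n_z}\chi(\mathfrak d)$. Use (7.10) for the terms with $N\mathfrak d\le X$. The other terms occur only when $N\mathfrak n_z>X$, and we bound them by Cauchy–Schwarz. This gives
$$\int r(\mathfrak n_z)\,d\mathcal A=\prod_{N\mathfrak p\le z,\ \mathfrak p\nmid\mathfrak D}\Big(1-\frac{\chi(\mathfrak p)}{N\mathfrak p}\Big)^{-1}+O\big(X^{-1}+\mathcal T^{1/2}(\log D)^{O(1)}\big).$$
Restoring the omitted primes of norm at most $D$ changes the product by at most a factor $(\log\log D)^{O(1)}$. Lemma 4 now gives (7.7). ∎

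## 8. Proof of Theorem B

Let $\chi_{10}$ be Igusa's cusp form. Mumford's relation $10\lambda=\delta_0+2\delta_1$ on $\overline{\mathcal M}_2$, in the arithmetic form of [HP, Theorem 4.5], gives
$$10h(A)=2\sum_pb_p-\big\langle\log\big(|\chi_{10}(\Omega)|(\det Y)^5\big)\big\rangle+O(1).\tag{8.1}$$

The function $|\chi_{10}|(\det Y)^5$ is bounded, since $\chi_{10}$ is a cusp form. On the fundamental domain one also has
$$|\chi_{10}(\Omega)|\ge\min(1,|z_{12}|)^2\exp(-O(y_2));$$
see [HP, §5].

The map $\operatorname{diag}(1,-1,1,-1)$ is an extra involution of $H_1(A,\mathbb Z)$. With $\sigma=\operatorname{diag}(1,-1)$, its antilinear part is
$$w\mapsto\tfrac i2(\Omega\sigma-\sigma\Omega)Y^{-1}\bar w.$$
So it has $|\nu_1|=|z_{12}|^2/\det Y$. Since $\det Y\gg1$, we get $2\log^+(1/|z_{12}|)\le\iota_\infty+O(1)$.

By Lemma 4, $\mathcal M\ll\mathcal L$. Propositions 2 and 6 therefore bound the archimedean term in (8.1) by $O(\mathcal L)$. This proves
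$$\sum_pb_p=5h(A)+O(\mathcal L).$$
Proposition 5 gives $h(A)\gg\log D$.

Suppose that the stable model of a conjugate of $C$ has local equation $xy=\pi$ at its node. Modulo $\pi$, it consists of two elliptic curves glued along a section. Its Jacobian modulo $\pi$ is their polarized product. The automorphism $(1,-1)$ of this product is an extra involution: it does not lie in $\mathbb Qe$, because $\Delta$ is not a square. Hence, by Proposition 2,
$$b_p\le\langle\iota_p\rangle\log p\le\varepsilon_p\log p+O(\mathcal L).$$

Finally, suppose that there are $s$ bad primes. We have $\sum_p\varepsilon_p\log p\le\log N\mathfrak f$, so
$$5h(A)-\log N\mathfrak f\le O\big((s+1)\mathcal L\big).$$
By Proposition 5 and $D=d_T(N\mathfrak f)^2$, the left side is at least
$$\tfrac5{12}\log d_T+\tfrac14\log N\mathfrak f-O(\log\log D)\ \ge\ \tfrac18\log D-O(\log\log D).$$
Therefore $s\gg\log\log D$. ∎

## References

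[AGHM] F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, *Faltings heights of abelian varieties with complex multiplication*, Ann. of Math. 187 (2018).

[BHK] Yu. Bilu, P. Habegger, L. Kühne, *No singular modulus is a unit*, IMRN (2020); arXiv:1805.07167.

[BY] J. Bruinier, T. Yang, *CM-values of Hilbert modular functions*, Invent. Math. 163 (2006).

[Ca] F. Campagna, *Effective bounds on differences of singular moduli that are S-units*, arXiv:2102.06396.

[Co] P. Colmez, *Sur la hauteur de Faltings des variétés abéliennes à multiplication complexe*, Compositio Math. 111 (1998).

[Fa] L. Fargues, in L. Fargues, A. Genestier, V. Lafforgue, *L'isomorphisme entre les tours de Lubin–Tate et de Drinfeld*, Progr. Math. 262 (2008).

[FLL] L. Frey, S. Le Fourn, E. Lorenzo García, *Explicit height estimates for CM curves of genus 2*, arXiv:2311.13403.

[GZ] B. Gross, D. Zagier, *On singular moduli*, J. reine angew. Math. 355 (1985).

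[Ha] P. Habegger, *Singular moduli that are algebraic units*, Algebra Number Theory 9 (2015).

[HMR] S. Herrero, R. Menares, J. Rivera-Letelier, *There are at most finitely many singular moduli that are S-units*, Compositio Math. 160 (2024); arXiv:2102.05041.

[HP] P. Habegger, F. Pazuki, *Bad reduction of genus 2 curves with CM jacobian varieties*, Compositio Math. 153 (2017); arXiv:1506.02485.

[Kh] I. Khayutin, *Joint equidistribution of CM points*, Ann. of Math. 189 (2019).

[Li] Y. Li, *Singular units and isogenies between CM elliptic curves*, Compositio Math. 157 (2021).

[LV] K. Lauter, B. Viray, *On singular moduli for arbitrary discriminants*, IMRN (2015); arXiv:1206.6942.

[Ro] H. Roskam, *On singular moduli for level 2 and 3*, arXiv:math/0304438.

[St] H. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).

[SW] P. Scholze, J. Weinstein, *Moduli of p-divisible groups*, Cambridge J. Math. 1 (2013); arXiv:1211.6357.

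[Vo] I. Vollaard, *Endomorphisms of quasi-canonical lifts*, Astérisque 312 (2007).

[YZ] X. Yuan, S. Zhang, *On the averaged Colmez conjecture*, Ann. of Math. 187 (2018).
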